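\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,url,hyperref}
\usepackage[centering]{geometry}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\A}{\mathbb A}
\renewcommand{\P}{\mathbb P}
\newcommand{\oQ}{\overline{\Q}}
\newcommand{\bV}{\mathbb V}
\newcommand{\bD}{\mathbb D}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\sE}{\mathscr E}
\newcommand{\sG}{\mathscr G}
\newcommand{\bfG}{\mathbf G}
\newcommand{\bfH}{\mathbf H}
\newcommand{\bfM}{\mathbf M}
\newcommand{\bfN}{\mathbf N}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fm}{\mathfrak m}
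\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\ff}{\mathfrak f}
\newcommand{\og}{\overline{\fg}}
\newcommand{\oh}{\overline{\fh}}
\newcommand{\om}{\overline{\fm}}
\newcommand{\on}{\overline{\fn}}
\newcommand{\sm}{\mathrm{sm}}
\newcommand{\an}{\mathrm{an}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Spec}{Spec}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[Transversality to special subvarieties]{Transversality to special subvarieties for varieties not defined over $\oQ$}
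\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Klingler and Tayou proved the Zilber--Pink conjecture for the subvarieties $X$ of a mixed Shimura variety having no non-trivial quotient defined over $\oQ$. Under a weaker hypothesis, we show that $X$ is transverse to all special subvarieties at once, outside a hypersurface of degree $O(\deg X)$. The linear bound is optimal. The same holds for arbitrary variations of mixed Hodge structures, assumed neither geometric nor absolute, with $\oQ$ replaced by a countable field. For a general $X$, all failures of transversality outside such a hypersurface come from a bounded number of quotients defined over that field.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{The Zilber--Pink conjecture and transversality}

Let $S$ be a smooth irreducible quasi-projective complex variety carrying an admissible, graded-polarizable, integral variation of mixed Hodge structures ($\Z$VMHS) $\bV$. We always assume that the monodromy of $\bV$ is neat, as it becomes on a finite \'etale cover. Write $(\bfG,\cD)$ for the generic Hodge datum and
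\[\varphi:S^\an\rightarrow\Gamma\backslash\cD\]
for the period map, see \cite{klingler}, \cite{gao-klingler}. For each Hodge subdatum $(\bfG',\cD')$, the irreducible components of the locus where $\varphi$ lands in the image of $\cD'$ are algebraic \cite{CDK}, \cite{BBKT}. These countably many subvarieties are called \emph{special}.

Let $X\subset S$ be a closed irreducible subvariety which is Hodge generic, that is, contained in no strict special subvariety. Its own special subvarieties are defined in the same way, using $\varphi_{|X}$. Such a subvariety $Z\subset X$, with generic Hodge datum $(\bfG_Z,\cD_Z)$, is \emph{atypical} if
\[\codim_{\varphi(X)}\varphi(Z)<\codim_{\cD}\cD_Z,\]
and \emph{typical} otherwise. The following conjecture goes back to Zilber \cite{Zilber} and Pink \cite{Pink}; this general form is due to Klingler \cite{klingler} and Baldi--Klingler--Ullmo \cite{BKU}.

\begin{conjecture}[Zilber--Pink]\label{ZP}
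The atypical special subvarieties of $X$ are contained in a strict Zariski-closed subset of $X$.
\end{conjecture}

Conjecture~\ref{ZP} is a statement about dimensions. It allows the typical intersections, which are often dense, to be singular or non-reduced. We study the following finer property.

\begin{definition}\label{def-transverse}
Let $Z\subset S$ be special, let $x\in Z$ be a smooth point of $X$, and let $\tilde\varphi$ be a lift of $\varphi$ to $\cD$ near $x$. We say that $X$ is \emph{transverse to $Z$ at $x$} if
\[d\tilde\varphi(T_xX)+T_{\tilde\varphi(x)}\cD_Z=T_{\tilde\varphi(x)}\cD\]
for the generic Hodge datum $(\bfG_Z,\cD_Z)$ of every analytic branch of $Z$ at $x$. A smooth open subset of $X$ is \emph{transverse to $Z$} if this holds at each of its points lying on $Z$.
\end{definition}

When $S=\Gamma\backslash\cD$ is a mixed Shimura variety, this is transversality in the usual sense. Suppose that a dense open subset $X^\circ\subset X$, on which $d\varphi_{|X}$ has constant rank, is transverse to all special subvarieties of $S$. Then the local analytic spaces $X^\circ\cap\tilde\varphi^{-1}(\cD')$ are all empty, or smooth of the expected codimension. So every special subvariety of $X$ meeting $X^\circ$ is typical, and Conjecture~\ref{ZP} holds for $X$.

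\subsection{Results}

We fix a locally closed embedding $S\subset\P^\ell$, and $\deg X$ is the degree of the closure of $X$ in $\P^\ell$. We begin with mixed Shimura varieties. These are taken connected, of neat level, and embedded over $\oQ$. The \emph{image} of $X$ in a quotient $S\twoheadrightarrow S'$ means the Zariski closure of its image.

\begin{theorem}\label{main-shimura}
For every mixed Shimura variety $S\subset\P^\ell$ there is a constant $c$ with the following property. Let $X\subset S$ be a Hodge generic closed irreducible subvariety. Suppose that whenever the image of $X$ in a quotient Shimura variety is defined over $\oQ$, that image is weakly special. Then there is a hypersurface $E\not\supset X$ of degree at most $c\deg X$ such that $X\setminus E$ is smooth and transverse to every special subvariety of $S$.
\end{theorem}

Klingler and Tayou \cite[Theorem 1.6]{KT} assume that every image defined over $\oQ$ is a point, and they obtain Conjecture~\ref{ZP}. Their hypothesis excludes every $X$ of positive dimension in a torus or in a product of modular curves, since such an $X$ dominates a quotient of dimension one. Theorem~\ref{main-shimura} allows dominant projections.

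\begin{corollary}\label{cor-simple}
Let $S$ be a pure Shimura variety with $\Q$-simple adjoint group. The conclusion of Theorem~\ref{main-shimura} holds for every Hodge generic closed irreducible $X\subset S$ not defined over $\oQ$. If $X$ is a curve, at most $c(\deg X)^2$ of its points lie on a special subvariety of codimension at least two or are points of tangency with a special divisor.
\end{corollary}

The bound on the degree is optimal. Moreover, for the larger class of weakly special subvarieties defined over $\oQ$, we find the exact condition for transversality.

\begin{proposition}\label{sharp}
\begin{enumerate}
\item For every $\Delta\geq1$ there is a curve $X\subset\mathbb G_m^2\subset\P^2$ of degree $\Delta$ satisfying the hypothesis of Theorem~\ref{main-shimura}, for which every $E$ as in that theorem has degree at least $\Delta$.
\item Let $X$ be a Hodge generic closed irreducible subvariety of a mixed Shimura variety $S$. Some dense Zariski-open subset of $X$ is transverse to all weakly special subvarieties defined over $\oQ$ if and only if no image $X'\subsetneq S'$ of $X$ in a quotient Shimura variety is defined over $\oQ$.
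\end{enumerate}
\end{proposition}

\begin{remark}
Conjecture~\ref{ZP} for subvarieties of pure Shimura varieties not defined over $\oQ$ is also treated by Barroero--Dill \cite{BD26}, Aslanyan--Eterovi\'c--Fowler \cite{AEF} and Aslanyan--Dill--Eterovi\'c--Fowler \cite{ADEF}. Very recently OpenAI \cite{OpenAI} released a proof of Conjecture~\ref{ZP} for all mixed Shimura varieties, and Alp\"oge announced another. We know these proofs only through the account in \cite{DO}, and do not use them. Theorem~\ref{main-shimura} goes beyond that conjecture because it also controls the typical intersections.

The earlier results on tangencies with special subvarieties that we know of concern curves in commutative algebraic groups or group schemes: March\'e--Maurin \cite{MM}, Corvaja--Demeio--Masser--Zannier \cite{CDMZ}, Ulmer--Urz\'ua \cite{UU}, Ottolini \cite{Ottolini}, Ballini--Capuano--Ottolini \cite{BCO}. As for degrees, Pila--Scanlon \cite{PS} bound a locus of non-constant unlikely intersections, in the pure case, by $O((\deg X)^{\dim S})$. Here $X\cap E$ has degree $O((\deg X)^2)$.
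\end{remark}

We now pass to an arbitrary $\Z$VMHS. From now on $k$ is a countable algebraically closed subfield of $\C$.

\begin{definition}\label{def-rational}
\begin{enumerate}
\item We call $k$ a \emph{field of rationality} for $(S,\bV)$ if $S\subset\P^\ell$ is defined over $k$ and one of the following holds:
\begin{itemize}
\item[(a)] the algebraic filtered bundle with connection $(\cV,\nabla,F^\bullet)$ attached to $\bV$ has a model over $k$;
\item[(b)] $S$ is a mixed Shimura variety with its canonical $k$-structure, and $\bV$ comes from a faithful representation of $\bfG$.
\end{itemize}
\item The \emph{$k$-closure} of $X$ is the smallest closed subvariety $\cX\supset X$ of $S$ defined over $k$.
\item A normal $\Q$-subgroup $\bfN\subset\bfG$ defines a quotient Hodge datum, hence a \emph{quotient} period map $\varphi_\bfN$. We say that $\varphi_\bfN(X)$ is \emph{defined over $k$} if $\dim\varphi_\bfN(X)=\dim\varphi_\bfN(\cX)$. We say that it is \emph{weakly special} if it has the dimension of the monodromy domain of $(\varphi_\bfN)_{|X}$.
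\end{enumerate}
\end{definition}

Since there are only countably many special subvarieties, \emph{every} $(S,\bV)$ has a field of rationality over which all special subvarieties of $S$ are defined.

\begin{theorem}\label{main-vmhs}
For every $\Z$VMHS $\bV$ on $S\subset\P^\ell$ there is a constant $c$ with the following property. Let $k$ be a field of rationality and let $X\subset S$ be a Hodge generic closed irreducible subvariety. Suppose that each $\varphi_\bfN(X)$ which is defined over $k$ is weakly special. Then there is a hypersurface $E\not\supset X$ of degree at most $c\deg X$ such that $X\setminus E$ is smooth and transverse to every special subvariety of $S$ defined over $k$. In particular, if all special subvarieties of $S$ are defined over $k$, then Conjecture~\ref{ZP} holds for $X$.
\end{theorem}

The counterpart in \cite[Theorem 1.11]{KT} requires $\bV$ to be geometric, and is conditional on the absoluteness of all geometric variations. If $\bV$ is the cohomology of an equisingular family defined over $\oQ$, Theorem~\ref{main-vmhs} applies unconditionally with $k=\oQ$. Absoluteness of this one variation would then say that no special subvariety is left out.

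\begin{corollary}\label{cor-vhs}
Let $\bV$ be pure, with $\bfG^{\mathrm{ad}}$ simple over $\Q$.
\begin{enumerate}
\item If $\varphi$ has finite fibers, then all but countably many Hodge generic closed irreducible $X\subset S$ are transverse to all special subvarieties outside a hypersurface $E\not\supset X$ of degree at most $c\deg X$. In particular they satisfy Conjecture~\ref{ZP}.
\item There is a dense Zariski-open $S^\circ\subset S$ such that the points of $S^\circ$ at which $S$ fails to be transverse to some special subvariety lie in countably many fibers of $\varphi$.
\end{enumerate}
\end{corollary}

Thus the special subvarieties of positive period dimension meeting $S^\circ$ are typical, which is the geometric Zilber--Pink theorem of \cite{BKU} in this case, and they are also generically reduced as components of Hodge loci.

Our last result makes no assumption on the field of definition of $X$. Its second part extends the reduction theorem of \cite{ADEF} from pure Shimura varieties to all $\Z$VMHS, over the field $k$.

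\begin{theorem}\label{main-structure}
Let $k$ be a field of rationality for $(S,\bV)$ over which all special subvarieties of $S$ are defined. There is a constant $c$ such that, for every Hodge generic closed irreducible $X\subset S$, there are a hypersurface $E\not\supset X$ of degree at most $c\deg X$, with $X\setminus E$ smooth, and at most $c$ quotients $\varphi_i:S^\an\to\Gamma_i\backslash\cD_i$, with $\varphi_i(X)$ defined over $k$, having the following properties.
\begin{enumerate}
\item If $X$ fails at $x\in X\setminus E$ to be transverse to some special subvariety, then for some $i$ we have $\varphi_i(x)\in\varphi_i(S(k))$, and $X$ fails at $x$ to be transverse to some special subvariety for the period map $\varphi_i$.
\item Each atypical special subvariety of $X$ not contained in $E$ is contracted by some $\varphi_i$ to a point whose Mumford--Tate domain has codimension greater than $\dim\varphi_i(X)$ in $\cD_i$.
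\end{enumerate}
\end{theorem}

\begin{remark}
Two questions are left open. We do not prove that \emph{every} Hodge generic subvariety of a mixed Shimura variety has a dense open subset transverse to all special subvarieties; Theorem~\ref{main-structure} reduces this to the $\oQ$-points of varieties defined over $\oQ$. Nor do we prove that $k=\oQ$ is allowed in Theorem~\ref{main-structure} for all geometric variations defined over $\oQ$. Also, our constants are not explicit.
\end{remark}

As in \cite{CGMM}, \cite{BD25} and \cite{KT}, we replace $X$ and each of its points by their $k$-closures. The geometric Zilber--Pink theorem used in \cite{KT} does not see tangencies, so we prove a tangential substitute, Theorem~\ref{geometric}. For this we express a failure of transversality along a subvariety by a system of differential equations, whose generic solutions are described by the Ax--Schanuel theorem. The idea of capturing special subvarieties by differential equations comes from \cite{HP}, \cite{PS}, \cite{BiDa}, and that of doing so in the period torsor from \cite{BU}. The exceptional locus turns out to be cut out by one of finitely many universal differential polynomials, much as the lines on a non-ruled surface lie in the zero set of Salmon's flecnode polynomial. This gives the linear bound.

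\section{Monodromy and the Ax--Schanuel theorem}

In this section we recall the Hodge theory that we need and derive an infinitesimal consequence of the Ax--Schanuel theorem.

Put $\cQ=\End\cV/F^0\End\cV$. A bar denotes the image in $\cQ$ of a subspace or subbundle of $\End\cV$. We use the same letter for a bundle and for its fiber at the point under discussion. Let $\theta:TS\to\cQ$ be the differential of the period map. In a frame of $\cV$ adapted to $F^\bullet$, it is the connection matrix modulo $F^0\End\cV$.

For an irreducible subvariety $W\subset S$, let $\bfG_W$ and $\bfH_W$ be the generic Mumford--Tate group and the algebraic monodromy group of $\bV$ on $W^\sm$. Their Lie algebras give flat algebraic subbundles $\fg_W$ and $\fh_W$ of $\End\cV$ over $W^\sm$. We write $\fg=\fg_S$. For a point $x$, with Hodge datum $(\bfG_x,\cD_x)$, the tangent spaces to $\cD_x$ and $\cD$ are $\og_x$ and $\og$.

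By neatness $\bfH_W$ is connected. It is therefore unchanged by pullback along a dominant morphism of smooth varieties. By Andr\'e \cite[\S5]{andre}, it is normal in $\bfG_W$ and its radical is unipotent. Hence $\fh_W$ is a subvariation of $\End\bV$, its image $\oh_W$ is a subbundle of $\cQ$, and its fibers are spanned by nilpotent endomorphisms. If $W$ is Hodge generic, $\bfH_W$ is a normal $\Q$-subgroup of $\bfG$.

In the same way, a normal $\Q$-subgroup $\bfN\subset\bfG$ gives subbundles $\fn\subset\End\cV$ and $\on\subset\cQ$ over $S$. The differential of $\varphi_\bfN$ is $\theta$ modulo $\on$, and $\dim\varphi_\bfN(W)$ is its maximal rank on $W^\sm$. The monodromy domain of $(\varphi_\bfN)_{|W}$ has dimension $\rk\,(\oh_W+\on)/\on$.

\begin{lemma}\label{fixed}
Let $W\subset S$ be irreducible.
\begin{enumerate}
\item At each $w\in W^\sm$ we have $\theta(T_wW)\subset\oh_W$ and $\fg_w+\fh_W=\fg_W$.
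\item For $\bfN$ normal in $\bfG$, the following are equivalent: $\varphi_\bfN$ is constant on $W$; $\theta(TW^\sm)\subset\on$; $\fh_W\subset\fn$.
\end{enumerate}
\end{lemma}

\begin{proof}
A faithful representation of $\bfG_W/\bfH_W$ gives a $\Z$VMHS on $W^\sm$ with trivial monodromy. It is constant by the theorem of the fixed part \cite{SZ}. So its period map has zero differential, and its Mumford--Tate group at $w$, which is the image of $\bfG_w$, is all of $\bfG_W/\bfH_W$. This proves (1).

In (2), the first two conditions are clearly equivalent, and the third implies them by (1). Assume the first, and take the variation given by a faithful representation of $\bfG/\bfN$. Its monodromy on $W^\sm$ acts by automorphisms of one graded-polarized integral mixed Hodge structure, so it is finite. As $\bfH_W$ is connected, $\bfH_W\subset\bfN$.
\end{proof}

Fix $w_0\in W^\sm$ and put $V=\cV_{w_0}$. In the bundle of isomorphisms $p:\cV_w\to V$, $w\in W^\sm$, let $\Sigma$ be the horizontal leaf through the identity of $V$. Its Zariski closure $\Omega$ is an $\bfH_{W,\C}$-torsor over $W^\sm$, the \emph{period torsor}, and it is a union of horizontal leaves \cite[\S2]{BT}. We use the Ax--Schanuel theorem of Bl\'azquez-Sanz--Casale--Freitag--Nagloo \cite[Theorem A]{BCFN}, in the form given by Bakker--Tsimerman \cite[Theorem 1.3]{BT}.

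\begin{theorem}\label{AS}
Let $Y\subset\Omega$ be an irreducible algebraic subvariety and $C$ an irreducible analytic component of $Y\cap\Sigma$. If $\dim Y-\dim C<\dim\bfH_W$, the projection of $C$ lies in a strict weakly special subvariety of $W^\sm$. In particular it is not Zariski-dense in $W$.
\end{theorem}

\begin{proposition}\label{key}
Let $\gamma:\bD\to S$ be a holomorphic map from a disc, and let $W$ be the Zariski closure of its image. Let $\fm\subset\gamma^*\End\cV$ be a flat subbundle whose fibers are Lie algebras spanned by nilpotent endomorphisms. Suppose that, for some integer $r$ and all $t\in\bD$,
\[\theta(\gamma'(t))\in\om\qquad\text{and}\qquad\dim\big(\theta(T_{\gamma(t)}S)+\om\big)\leq r.\]
Then $\dim(\theta(T_wS)+\oh_W)\leq r$ for all $w\in W^\sm$.
\end{proposition}

\begin{proof}
Replacing $\bD$ by any smaller disc does not change $W$. So we may assume that $\gamma(\bD)\subset W^\sm$ and that $\om$ has constant rank. Form $\Sigma\subset\Omega$ with base point $\gamma(0)$, and let $\tilde\gamma:\bD\to\Sigma$ be the lift of $\gamma$ through the identity. Let $Y\subset\Omega$ be the Zariski closure of $\tilde\gamma(\bD)$. It is irreducible and dominates $W$.

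Let $\fm_0\subset\End V$ be the fiber of $\fm$ at $0$. Being spanned by nilpotent elements, it is the Lie algebra of a connected algebraic group $\bfM$ \cite[\S7]{Borel}. For $p\in\Omega$ put $\fm_p=p^{-1}\fm_0\,p$. By flatness, $\fm_{\tilde\gamma(t)}$ is the fiber of $\fm$ at $t$. The condition
\begin{equation}\label{rank}
\dim\big(\theta(T_wS)+\om_p\big)\leq r
\end{equation}
on a point $p\in\Omega$ above $w$ is Zariski-closed, so it holds on all of $Y$.

Let $\pi$ be the algebraic map $p\mapsto p(F^\bullet_w)$ from $\Omega$ to a flag variety of $V$. Using $p$, identify the tangent space at $\pi(p)$ with $\cQ_w$. Then $d\pi$ maps the horizontal tangent space at $p$ onto $\theta(T_wW)$ and the vertical one onto $\oh_W$. The tangent space to the $\bfM$-orbit of $\pi(p)$ is $\om_p$.

By hypothesis, $f=\pi\circ\tilde\gamma$ satisfies $f'(t)=A(t)\cdot f(t)$ for some holomorphic map $A:\bD\to\fm_0$. Hence $f(t)=m(t)f(0)$, where $m:\bD\to\bfM(\C)$ solves $m'=Am$, $m(0)=1$. Thus $f$ stays in one $\bfM$-orbit $O$. Since $O$ is locally closed, $\pi$ maps a dense Zariski-open subset of $Y$ into $O$.

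Let $C$ be a component of $Y\cap\Sigma$ containing $\tilde\gamma(\bD)$. Theorem~\ref{AS} gives $\dim C\leq\dim Y-\dim\bfH_W$. Choose $p_0\in C$ lying on no other component. Near $p_0$, a flat trivialization of $\Omega$ gives a holomorphic submersion $\lambda$ to $\bfH_W(\C)$ whose fibers are the local horizontal leaves. The fiber of $\lambda_{|Y}$ at $p_0$ has dimension at most $\dim Y-\dim\bfH_W$, and by semicontinuity so do the nearby fibers. Therefore $\lambda_{|Y}$ is a submersion on a non-empty analytic open subset of $Y^\sm\cap\pi^{-1}(O)$.

At a point $p$ of this subset, $T_p\Omega$ is the sum of $T_pY$ and the horizontal tangent space. Applying $d\pi$ gives $\oh_W\subset\om_p+\theta(T_wW)$. With \eqref{rank}, this proves the required inequality for a Zariski-dense set of $w\in W^\sm$. It is a closed condition, so it holds for all $w$.
\end{proof}

\section{Uniform differential elimination}

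This section is purely algebraic. Fix $a\geq0$. A \emph{differential ring} is a commutative $\Q$-algebra $R$ with commuting derivations $\partial_1,\dots,\partial_a$.

\begin{definition}
A \emph{system} $\sE$ over $R$, in unknowns $y=(y_1,\dots,y_m)$ with $m\geq a$, consists of a finite set $\cP\subset R[y]$, a subset $J\subset\{1,\dots,m\}$ and polynomials $Q_j\in R[y]$ for $j\in J$. A \emph{solution} with values in a ring $B$ is a ring homomorphism $\psi:R[y]\to B$, together with a derivation $\delta$ of $B$, such that
\[\psi(\cP)=0,\qquad\delta\psi(y_j)=\psi(Q_j)\ \ (j\in J),\qquad\delta\psi(f)=\sum_{i=1}^a\psi(y_i\,\partial_if)\ \ (f\in R).\]
If $R$ is a domain, a solution is \emph{generic} if $\psi$ is injective on $R$ and $B$ is a finitely generated field extension of $\Frac R$. A solution $(\psi',\delta')$ is a \emph{specialization} of $(\psi,\delta)$ if $\ker\psi\subset\ker\psi'$.
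\end{definition}

The next lemma is a relative form of the usual elimination procedure for first order equations, compare \cite{HP}.

\begin{lemma}\label{elim}
Let $\sE$ be a system over a differential domain $R$. There are $g\in R\setminus\{0\}$ and finitely many solutions $(\psi_l,\delta_l)$, with values in flat finitely presented $R$-algebras $B_l$, having the following property. For each solution $(\psi,\delta)$ with values in a field and with $\psi(g)\neq0$, the ring homomorphism $\psi$ factors through some $\psi_l$.
\end{lemma}

\begin{proof}
Let $K=\Frac R$. We use Noetherian induction on the ideal $I=\cP K[y]$. If $I=K[y]$, take for $g$ a non-zero element of $R\cap\cP R[y]$; no solution has $\psi(g)\neq0$. If $I$ is proper and not prime, there are $f_1,f_2\in R[y]\setminus I$ with $f_1f_2\in\cP R[y]$. Each solution in a field kills $f_1$ or $f_2$, and we apply the induction hypothesis to $\cP\cup\{f_1\}$ and $\cP\cup\{f_2\}$.

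Suppose that $I$ is prime, and put $A=R[y]/(\cP)$. The field $F=\Frac(K[y]/I)$ is the direct limit of the rings $A[1/h]$, $h\in R[y]\setminus I$. For $f\in R[y]$ put $f^\flat=\sum_{i\leq a}y_i\,\partial_if$, where $\partial_i$ acts on the coefficients. Consider the linear equations in $u_1,\dots,u_m$, with coefficients in $A$,
\begin{equation}\label{linear}
f^\flat+\sum_j\frac{\partial f}{\partial y_j}\,u_j=0\ \ (f\in\cP),\qquad u_j=Q_j\ \ (j\in J).
\end{equation}
For any solution $(\psi,\delta)$, the elements $\delta\psi(y_j)$ satisfy the image of \eqref{linear} under $\psi$.

If \eqref{linear} has no solution in $F$, some linear combination of these equations reads $0=1$, already over some $A[1/h]$. Then every solution of $\sE$ in a field kills $h$.

Otherwise \eqref{linear} has a solution $u$ in some $B=A[1/h]$. By generic flatness, after multiplying $h$ by a non-zero element of $R$, we may assume that $B$ is flat over $R$. The derivation $f\mapsto f^\flat+\sum_j(\partial f/\partial y_j)u_j$ from $R[y]$ to $B$ kills $\cP$, so it induces a derivation of $B$. We obtain a solution with values in $B$, through which every solution in a field with $\psi(h)\neq0$ factors.

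In both cases we conclude by applying the induction hypothesis to $\cP\cup\{h\}$.
\end{proof}

\begin{proposition}\label{uniform}
Let $\cR$ be a ring of differential polynomials over $\Q$ in finitely many indeterminates, and let $\sE$ be a system over $\cR$. There are a finite set $\sG\subset\cR$ and an integer $c$ with the following property. For each differential homomorphism $\alpha:\cR\to R$ to a differential domain, there are $g\in\sG$ with $\alpha(g)\neq0$, and at most $c$ generic solutions of $\alpha(\sE)$, such that every solution $(\psi,\delta)$ of $\alpha(\sE)$ in a field with $\psi(\alpha(g))\neq0$ is a specialization of one of them.
\end{proposition}

\begin{proof}
By the Ritt--Raudenbush basis theorem \cite[Chapter III]{Kolchin}, the radical differential ideals of $\cR$ satisfy the ascending chain condition, and each is a finite intersection of prime differential ideals. We show, by Noetherian induction on a prime differential ideal $\fp$, that some $\sG$ and $c$ work for all $\alpha$ which kill $\fp$. The case $\fp=0$ is the proposition.

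Apply Lemma~\ref{elim} over $R_0=\cR/\fp$. We get the class of some $g\in\cR\setminus\fp$, and solutions with values in algebras $B_l$. If $\alpha(g)=0$, then $\alpha$ kills one of the finitely many minimal prime differential ideals containing $\fp$ and $g$, and the induction hypothesis applies.

Suppose that $\alpha(g)\neq0$. The formula
\[b\otimes f\longmapsto\delta_lb\otimes f+\sum_{i\leq a}\psi_l(y_i)\,b\otimes\partial_if\]
defines a derivation of $B'_l=B_l\otimes_{R_0}R$; it is well defined because of the way $\delta_l$ acts on $R_0$. This gives a solution of $\alpha(\sE)$ with values in $B'_l$. By flatness, the minimal primes of $B'_l$ lie over $0\subset R$, so they are those of $B'_l\otimes_R\Frac R$. By B\'ezout's inequality, their number is bounded in terms of a presentation of $B_l$. In characteristic zero, minimal primes are stable under derivations. Hence their residue fields give generic solutions of $\alpha(\sE)$.

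Let $(\psi,\delta)$ be a solution of $\alpha(\sE)$ in a field, with $\psi(\alpha(g))\neq0$. It restricts to a solution over $R_0$, which factors through some $B_l$. So $\psi$ factors through $B'_l$, and the kernel of the resulting map contains a minimal prime. Thus $(\psi,\delta)$ is a specialization of one of our generic solutions.
\end{proof}

\section{Geometric transversality}

Let $U$ be a smooth irreducible complex variety with an \'etale morphism $(z_1,\dots,z_a):U\to\A^a$, and put $\partial_i=\partial/\partial z_i$. By Zariski's main theorem $U$ is quasi-affine. Let $\bV$ be a $\Z$VMHS of rank $n$ on $U$, with neat monodromy and generic Mumford--Tate group $\bfG$. Suppose that $\cV$ has a frame adapted to $F^\bullet$, with connection matrix $\sum_i\omega_i\,dz_i$. For $W\subset U$ closed irreducible and $\bfN$ normal in $\bfG$, put
\[\rho(W)=\max_{w\in W^\sm}\dim\big(\theta(T_wU)+\oh_W\big),\qquad\rho(\bfN)=\max_{u\in U}\dim\big(\theta(T_uU)+\on\big).\]

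\begin{theorem}\label{geometric}
There are an integer $c$ and a finite set $\sG$ of differential polynomials over $\Q$, depending only on $a$ and $n$, with the following property. For $(U,\bV)$ as above, there are
\begin{itemize}
\item a non-zero $g\in\cO(U)$, obtained by evaluating an element of $\sG$ at the entries of the $\omega_i$,
\item at most $c$ normal subgroups $\bfN_i\subset\bfG$, each the monodromy group of a Hodge generic subvariety,
\end{itemize}
such that every closed irreducible $W\subset U$ with $g_{|W}\neq0$ satisfies $\fh_W\subset\fn_i$ and $\rho(W)=\rho(\bfN_i)$ for some $i$.
\end{theorem}

\begin{proof}
In the given frame, $F^0\End\cV$ is an algebra $\ff$ of block triangular matrices, for which there are finitely many possibilities. For $0\leq r\leq n^2$ we define a system $\sE_r$ over $\cO(U)$. Its first $a$ unknowns are $v_1,\dots,v_a$. The others are the entries of $n\times n$ matrices $A_1,\dots,A_{n^2}$ and scalars $b_{ij}^l$, $b_i^l$, $b^l$. With $\omega(v)=\sum_iv_i\omega_i$, the equations are
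\begin{gather}
A_i^n=0,\qquad[A_i,A_j]=\sum_lb_{ij}^lA_l,\label{E1}\\
\delta A_i=-[\omega(v),A_i]+\sum_lb_i^lA_l,\label{E2}\\
\omega(v)\equiv\sum_lb^lA_l\pmod{\ff},\label{E3}\\
\rk\big(\omega_1,\dots,\omega_a,A_1,\dots,A_{n^2}\bmod\ff\big)\leq r.\label{E4}
\end{gather}
This is the image of a system over the ring of differential polynomials in the entries of the $\omega_i$, depending only on $a,n,\ff,r$. Proposition~\ref{uniform} gives a function $g_r\neq0$ and a bounded number of generic solutions of $\sE_r$. Put $g=\prod_rg_r$.

\medskip
\emph{Each generic solution gives a normal subgroup.} A generic solution of $\sE_r$ takes values in the function field of a smooth irreducible variety $Y$ dominating $U$. Its derivation $\delta$ is $\C$-linear, and $\delta z_i=v_i$. After shrinking $Y$, we may assume that $\delta$ is a regular vector field, that all the unknowns are regular functions, and that the span of the $A_i$ has constant rank. For a normal $\Q$-subgroup $\bfN\subset\bfG$, let $Y_\bfN\subset Y$ be the Zariski-closed set of points $\eta$, with image $u\in U$, such that
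\begin{equation}\label{YN}
\theta\Big(\sum_iv_i(\eta)\,\partial_i\Big)\in\on\qquad\text{and}\qquad\dim\big(\theta(T_uU)+\on\big)\leq r.
\end{equation}

Take $\eta\in Y$ above a Hodge generic point. Let $\gamma$ be the projection to $U$ of the integral curve of $\delta$ through $\eta$, and let $W$ be the Zariski closure of its image. Then $W$ is Hodge generic, so $\bfN=\bfH_W$ is normal in $\bfG$. Equations \eqref{E1}--\eqref{E4} say that $\gamma$ and the span $\fm$ of the $A_i$ satisfy the hypotheses of Proposition~\ref{key}. By that proposition and Lemma~\ref{fixed}(1), the conditions \eqref{YN} hold at the points of the integral curve above $W^\sm$. By continuity $\eta\in Y_\bfN$.

So $Y$ is covered by countably many such $Y_\bfN$ and by the preimages of the strict special subvarieties of $U$. Hence $Y=Y_\bfN$ for one of these groups $\bfN$. In particular $\rho(\bfN)\leq r$. Let the $\bfN_i$ be the groups obtained in this way, one for each $r$ and each of the chosen generic solutions of $\sE_r$.

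\medskip
\emph{Each subvariety gives solutions.} Let $W\subset U$ be closed irreducible with $g_{|W}\neq0$, and put $r=\rho(W)$. Let $L$ be an algebraic closure of $\C(W)$. The period torsor has a point over $L$, so $\fh_W\otimes L$ is conjugate to the extension to $L$ of a fiber of $\fh_W$. It is thus spanned by nilpotent matrices $A_1,\dots,A_{n^2}$.

Let $\delta$ be any rational vector field on $W$, extended to a derivation of $L$, and put $v_i=\delta z_i$. We get a solution of $\sE_r$ in $L$. Indeed \eqref{E1} holds because $\fh_W$ is a Lie algebra, \eqref{E2} because it is flat, \eqref{E3} by Lemma~\ref{fixed}(1), and \eqref{E4} by the choice of $r$. This solution does not kill $g_r$, so it is a specialization of one of the chosen generic solutions. Let $\bfN_i$ be the corresponding group. Since $U$ is quasi-affine, the closed subset $\theta^{-1}(\on_i)$ of $TU=U\times\A^a$ is cut out by elements of $\cO(U)[v]$. They are killed by the generic solution, hence by its specialization. So $\theta(\delta)\in\on_i$ and $\rho(\bfN_i)\leq r$.

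The vector space of all $\delta$ is therefore the union of the finitely many subspaces $\{\delta:\theta(\delta)\in\on_i\}$ with $\rho(\bfN_i)\leq r$. It must equal one of them. For that $i$, Lemma~\ref{fixed}(2) gives $\fh_W\subset\fn_i$. Then $r=\rho(W)\leq\rho(\bfN_i)\leq r$.
\end{proof}

\section{Reduction to the quotients defined over \texorpdfstring{$k$}{k}}

We return to $S\subset\P^\ell$ and $\bV$, with a field of rationality $k$. For $x\in S(\C)$ let $W_x$ be its $k$-closure. The point $x$ lies in every dense open subset of $W_x$ defined over $k$; in particular it is a smooth point. Let $\fh^k_x$ be the fiber of $\fh_{W_x}$ at $x$. All the results of the introduction will follow from the next theorem.

\begin{theorem}\label{master}
There is a constant $c$, depending only on $S\subset\P^\ell$ and $\bV$, with the following property. Let $X\subset S$ be Hodge generic, closed and irreducible, with $k$-closure $\cX$. There are a hypersurface $E\not\supset X$ of degree at most $c\deg X$, and at most $c$ normal subgroups $\bfN_i\subset\bfG$, each the monodromy group of a Hodge generic subvariety, such that $X\setminus E$ is smooth, $d\varphi_{|X}$ has constant rank on it, and for each $x\in X\setminus E$ there is an $i$ with:
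\begin{enumerate}
\item[(i)] $\fh_x^k\subset\fn_i$;
\item[(ii)] $\theta(T_xX)+\oh{}_x^k=\theta(T_xX)+\on_i$;
\item[(iii)] the rank of $d\varphi_{\bfN_i}$ on $T_xX$ is $\dim\varphi_{\bfN_i}(\cX)$.
\end{enumerate}
\end{theorem}

Condition (iii) implies that $\varphi_{\bfN_i}(X)$ is defined over $k$, and that $(\varphi_{\bfN_i})_{|X}$ has constant rank near $x$.

\subsection{Preliminaries}

\begin{lemma}\label{rational}
If $W\subset S$ is irreducible and defined over $k$, then so is the closed subset $\cF_W=\theta^{-1}(\oh_W)$ of $TS_{|W^\sm}$.
\end{lemma}

\begin{proof}
Consider case (a) of Definition~\ref{def-rational}. As $\nabla$ has regular singularities, the group $\bfH_{W,\C}$ at $w\in W^\sm$ is the stabilizer of the fibers at $w$ of all flat algebraic subbundles of all direct sums of tensor powers of $\cV$ and $\cV^\vee$ over $W^\sm$. This description is invariant under $\Aut(\C/k)$. So $\fh_W$ is defined over $k$, as are $F^\bullet$ and $\theta$.

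In case (b), let $j:S_W\to S$ be the finite Shimura morphism given by the generic Hodge datum of $W$, and let $p$ be the quotient map of $S_W$ by $\bfH_W$, at neat level. Both are defined over $\oQ$ \cite{Pink-thesis}. The period map of $W^\sm$ is a section of $j$ over $W^\sm$. Its image is a component of $j^{-1}(W^\sm)$, hence is defined over $k$. Along this image, $\cF_W=dj(\ker dp)$.
\end{proof}

The degree of $\cX$ cannot be bounded in terms of $\deg X$. The next lemma shows that its jets \emph{along $X$} nevertheless have small degree. We work in a standard chart $\A^\ell\subset\P^\ell$ meeting $X$, with coordinates $z_1,\dots,z_\ell$. Put $d=\dim X$, $a=\dim\cX$ and $\Delta=\deg X$. Restriction embeds $k(\cX)$ in $\C(X)$. So we may order the coordinates in such a way that $z_1,\dots,z_d$ is a transcendence basis of $\C(X)/\C$ and $z_1,\dots,z_a$ is one of $k(\cX)/k$. Let $\cU$ be the open subset of the normalization of $\cX\cap\A^\ell$ on which $(z_1,\dots,z_a)$ is \'etale. It is defined over $k$, as are its coordinate vector fields $\partial_1,\dots,\partial_a$.

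\begin{lemma}\label{jets}
There are a constant $c_0$, depending only on $\ell$, and a polynomial $q$ of degree at most $c_0\Delta$, non-zero on $X$, such that $X^\circ=X\cap\A^\ell\cap\{q\neq0\}$ has the following properties.
\begin{enumerate}
\item $X^\circ$ is smooth, and its tangent bundle is spanned by vector fields whose coordinates are polynomials of degree at most $c_0\Delta$.
\item The inclusion of $X^\circ$ in $\cX$ lifts to $\cU$. If $x\in X^\circ$ has $k$-closure $W$ in $\cU$, then $T_x\cU=T_xX+T_xW$.
\item For each multi-index $\nu$ and each $j\leq\ell$, the function $q^{2|\nu|}\,\partial^\nu z_j$ agrees on $X^\circ$ with a polynomial of degree at most $1+2c_0|\nu|\Delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may replace $X$ and $\cX$ by the closures in $\A^\ell$ of their affine parts. For $j>d$, let $f_j(z_1,\dots,z_d,z_j)$ be an irreducible equation of the projection of $X$ to $\A^{d+1}$. It has degree at most $\Delta$, and $q_0=\prod_{j>d}\partial f_j/\partial z_j$ is non-zero on $X$. The scheme $\{f_{d+1}=\dots=f_\ell=0,\ q_0\neq0\}$ is \'etale over $\A^d$, and $X\cap\{q_0\neq0\}$ is one of its connected components.

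Let $K\subset\C$ be a finitely generated extension of $k$ over which $X$ and the $f_j$ are defined, with transcendence basis $t_1,\dots,t_e$. Then $(z_1,\dots,z_d,t_1,\dots,t_e)$ is a transcendence basis of $K(X)/k$. Let $\xi_1,\dots,\xi_{d+e}$ be the corresponding partial derivatives, multiplied by $q_0$. Differentiating $f_j=0$ shows that each $\xi_\mu z_j$ is given by a polynomial in $K[z]$ of degree at most $\ell\Delta$. Here we use that differentiating the coefficients of a polynomial does not raise its degree. The fields $\xi_1,\dots,\xi_d$ give (1).

Since $z_1,\dots,z_a$ are algebraically independent over $k$, the matrix $(\xi_\mu z_j)_{\mu,\,j\leq a}$ has a non-zero minor $q_1$ of size $a$. Put $q=q_0q_1$. By Cramer's rule there are combinations $\tilde\partial_1,\dots,\tilde\partial_a$ of $a$ of the $\xi_\mu$ with $\tilde\partial_iz_j=\delta_{ij}$ for $j\leq a$. For a suitable $c_0$, we have $\deg q\leq c_0\Delta$, and each $q\tilde\partial_i$ sends polynomial functions to polynomial functions, raising the degree by at most $c_0\Delta$. The derivation $\tilde\partial_i$ agrees with $\partial_i$ on a transcendence basis of $k(\cX)$, hence on $k(\cX)$. Now (3) follows by induction from
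\[\tilde\partial_i(P/q^m)=\big(q\cdot q\tilde\partial_iP-mP\cdot q\tilde\partial_iq\big)/q^{m+2}.\]

For (2), spread $\Spec K[X][1/q]$ out to a smooth morphism $\cY\to B$ of smooth irreducible $k$-varieties, with $k(B)=K$. Shrinking $B$, we may assume that $(z_1,\dots,z_d,t_1,\dots,t_e)$ is \'etale on $\cY$ and that $q_0,q_1$ are units. Then $(z_1,\dots,z_a):\cY\to\A^a$ is a submersion. As $\cY$ is normal and dominates $\cX$, it maps to the normalization $\widetilde\cX$. Through each point of the image, $\widetilde\cX\to\A^a$ therefore has a local holomorphic section. A normal germ is irreducible and $\dim\widetilde\cX=a$, so this section is a local isomorphism. Hence $\cY$ maps to $\cU$, and this map is a submersion.

The variety $X^\circ$ is the fiber of $\cY$ at the point of $B(\C)$ given by $K\subset\C$, so it lifts to $\cU$. For $x\in X^\circ$, the $k$-closure $W'$ of $x$ in $\cY$ dominates $B$. By generic smoothness, $W'\to B$ is smooth at $x$. Thus $T_x\cY=T_xX+T_xW'$, and pushing forward to $\cU$ gives (2).
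\end{proof}

\subsection{The proof}

\begin{proof}[Proof of Theorem~\ref{master}]
Here \emph{bounded} means bounded in terms of $S\subset\P^\ell$ and $\bV$. Cover $S$ by finitely many affine open subsets $S_0=\overline S\cap\A^\ell\cap\{s\neq0\}$, with $\A^\ell$ a standard chart and $s\in\C[z]$, on each of which $\cV$ has a frame adapted to $F^\bullet$. On $S_0$, write the connection matrix as $\sum_{j\leq\ell}\omega^{(j)}dz_j$, with entries of $\omega^{(j)}$ in $\C[z,1/s]$. These choices do not depend on $X$.

Choose $S_0$ meeting $X$, and use the notation of Lemma~\ref{jets}. Let $U\subset\cU$ be the preimage of $S_0$. The pullback of $\bV$ to $U$ has generic Mumford--Tate group $\bfG$, and $\omega_i=\sum_j\omega^{(j)}\partial_iz_j$. Theorem~\ref{geometric} gives a function $g\neq0$ and boundedly many groups $\bfN_i$. A bounded power of $s$ times $g$ is a complex polynomial of bounded degree in the $\partial^\nu z_j$, with $|\nu|$ bounded. Expanding its coefficients in a basis of $\C$ over $k$, we write it as
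\[\lambda_1g_1+\dots+\lambda_mg_m.\]
Here the $\lambda_l\in\C$ are linearly independent over $k$, the $g_l$ are polynomials of the same kind with coefficients in $k$, and we may assume that $g_1\neq0$ on $\cU$.

Since $g_1$ is defined over $k$, it does not vanish identically on $X^\circ$. By Lemma~\ref{jets}(3), a bounded power of $q$ times $g_1$ agrees on $X^\circ$ with a polynomial $P$ of degree $O(\Delta)$. Next apply $\theta$ to the vector fields of Lemma~\ref{jets}(1), take a minor of the largest size that is non-zero on $X$, and clear the powers of $s$. This gives a polynomial $P'$ of degree $O(\Delta)$. Let $E$ be the union of the hyperplane at infinity and $\{sqPP'=0\}$. It has degree $O(\Delta)$ and does not contain $X$. Moreover $X\setminus E$ is smooth, and $d\varphi_{|X}$ has constant rank on it.

\medskip
Let $x\in X\setminus E$, and let $W$ be its $k$-closure in $\cU$. As $g_1(x)\neq0$, the restriction of $g_1$ to $W$ is non-zero. Since $W$ and the $g_l$ are defined over $k$, the independence of the $\lambda_l$ shows that $g$ is non-zero on $W\cap U$. So there is an $i$ with $\fh_W\subset\fn_i$ and $\rho(W\cap U)=\rho(\bfN_i)$.

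On a dense open subset of $W$ defined over $k$, the map to $W_x^\sm$ is \'etale and $\fh_W$ is the pullback of $\fh_{W_x}$. This subset contains $x$, which gives (i). At its points $w$,
\[\dim\big(\theta(T_w\cU)+\oh_W\big)=a+\rk\oh_W-\dim\big(T_w\cU\cap\cF_{W_x}\big).\]
By Lemma~\ref{rational}, the locus where the last dimension is minimal is open and defined over $k$. So it contains $x$, and
\[\rho(\bfN_i)=\dim\big(\theta(T_x\cU)+\oh{}^k_x\big)\leq\dim\big(\theta(T_x\cU)+\on_i\big)\leq\rho(\bfN_i).\]
The two spaces are thus equal, of dimension $\rho(\bfN_i)$.

Finally $T_x\cU=T_xX+T_xW$ by Lemma~\ref{jets}(2), and $\theta(T_xW)\subset\oh{}^k_x\subset\on_i$ by Lemma~\ref{fixed}(1). So we may replace $T_x\cU$ by $T_xX$ in both spaces. This gives (ii). It also gives (iii), because $\rho(\bfN_i)-\rk\on_i=\dim\varphi_{\bfN_i}(\cX)$.
\end{proof}

\section{Proof of Theorem~\ref{main-vmhs}}

Let $Z\subset S$ be closed irreducible, with normalization $\widetilde Z$. As $\pi_1(Z^\sm)\to\pi_1(\widetilde Z)$ is surjective, $\fh_Z$ and $\fg_Z$ extend to flat subbundles of $\End\cV$ over $\widetilde Z$. So they have fibers at each branch of $Z$ at a point $x$. Hodge tensors remain Hodge in the limit, hence $\fg_x\subset\fg_Z$ on each branch.

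\begin{lemma}\label{branch}
If $Z$ is defined over $k$, then $\fh^k_x\subset\fh_Z\subset\fg_Z$ on each branch of $Z$ at $x$.
\end{lemma}

\begin{proof}
A branch is a point $\tilde x\in\widetilde Z$ above $x$. The $k$-closure of $\tilde x$ in $\widetilde Z$ dominates $W_x$, so it has the same algebraic monodromy group as $W_x$. That group is contained in the monodromy group of $\widetilde Z$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main-vmhs}]
Take $E$ from Theorem~\ref{master}. Let $x\in X\setminus E$, and let $\bfN=\bfN_i$ satisfy (i)--(iii) at $x$. By (iii), $\varphi_\bfN(X)$ is defined over $k$, so by hypothesis it is weakly special. By (iii) again, the inclusion $\theta(T_xX)+\on\subset\oh_X+\on$ of Lemma~\ref{fixed}(1) is then an equality. With (ii) we get
\[\theta(T_xX)+\oh{}^k_x\supset\oh_X.\]
Let $Z\ni x$ be a special subvariety defined over $k$. On each of its branches at $x$, the algebra $\fg_Z$ contains $\fh_x^k$ and $\fg_x$. Hence
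\[\theta(T_xX)+\og_Z\supset\oh_X+\og_x=\og,\]
where the equality is Lemma~\ref{fixed}(1) for the Hodge generic variety $X$. This is the required transversality. The last assertion follows as explained after Definition~\ref{def-transverse}.
\end{proof}

For every $x\in S(\C)$, some special subvariety has a branch at $x$ with generic Hodge datum $(\bfG_x,\cD_x)$: take a local component of $\tilde\varphi^{-1}(\cD_x)$. It follows that $X$ is transverse to all special subvarieties at a smooth point $x$ if and only if
\begin{equation}\label{criterion}
\theta(T_xX)+\og_x=\og.
\end{equation}
If all special subvarieties of $S$ are defined over $k$, it also follows, by Lemma~\ref{branch}, that
\begin{equation}\label{absolute}
\fh^k_x\subset\fg_x\qquad\text{for all }x\in S(\C).
\end{equation}

\begin{proof}[Proof of Corollary~\ref{cor-vhs}]
Choose a field of rationality $k$ over which all special subvarieties are defined. A normal subgroup $\bfN\subset\bfG$ is central or contains $\bfG^{\mathrm{der}}$. Accordingly $\on=0$ or $\on=\og$.

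(1) Only countably many $X$ are defined over $k$, and any other has $\dim X<\dim\cX$. As $\varphi$ has finite fibers, $\varphi_\bfN(X)$ is then not defined over $k$ when $\on=0$. It is a point when $\on=\og$. So Theorem~\ref{main-vmhs} applies.

(2) Apply Theorem~\ref{master} to $X=S$ and put $S^\circ=S\setminus E$. Let $x\in S^\circ$, with index $i$. If $\on_i=\og$, then (ii) and \eqref{absolute} give \eqref{criterion}. If $\on_i=0$, then (i) and Lemma~\ref{fixed}(1) show that $\varphi$ is constant on $W_x$. So $\varphi(x)$ lies in the countable set $\varphi(S(k))$.
\end{proof}

\section{Proof of Theorem~\ref{main-shimura}}

Let $S$ be a mixed Shimura variety. A faithful representation of $\bfG$ defines an admissible graded-polarizable $\Z$VMHS on $S$ whose period map is the identity \cite{Pink-thesis}, \cite[Part II]{Wildeshaus}. Then $\oQ$ is a field of rationality, and $\theta$ identifies $TS$ with $\og$. Special subvarieties and quotient maps $p:S\to S'$ are defined over $\oQ$.

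\begin{proof}[Proof of Theorem~\ref{main-shimura} and Corollary~\ref{cor-simple}]
Let $X'$ be the image of $X$ in $S'$. Its $\oQ$-closure is the image of $\cX$. So $X'$ is defined over $\oQ$ in the sense of Definition~\ref{def-rational} if and only if it is so in the usual sense. The two meanings of ``weakly special'' agree as well, since the weakly special closure of a subvariety is the image of its monodromy domain. Theorem~\ref{main-shimura} is thus the case $k=\oQ$ of Theorem~\ref{main-vmhs}.

In Corollary~\ref{cor-simple}, each quotient map is constant or finite. If it is finite, $X$ is a component of $p^{-1}(X')$, so $X'$ is not defined over $\oQ$. Hence the theorem applies. The bound for curves is B\'ezout's theorem for $X\cap E$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{sharp}]
(1) For a transcendental $t$, let $X\subset\mathbb G_m^2$ be the curve
\[z_1^\Delta-1=t\,(z_2^\Delta-1).\]
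Its projective closure is smooth, hence irreducible. It is not defined over $\oQ$, so it is Hodge generic, and its image in a quotient of dimension two is not defined over $\oQ$. Its image in any other quotient is a point or the whole quotient. So the hypothesis of Theorem~\ref{main-shimura} holds. The $\Delta^2$ points with $z_1^\Delta=z_2^\Delta=1$ are special and lie on $X$, so they must lie on $E$. By B\'ezout's theorem, $\deg E\geq\Delta$.

(2) Suppose that no image $X'\subsetneq S'$ is defined over $\oQ$. Take $x\in X\setminus E$ and $i$ as in Theorem~\ref{master}. By (iii), $T_xX+\on_i=T_xS$. By (ii), $T_xX+\oh{}^k_x=T_xS$. Each branch at $x$ of a weakly special subvariety $Z$ has tangent space $\oh_Z$. If $Z$ is defined over $\oQ$, this space contains $\oh{}^k_x$ by Lemma~\ref{branch}. So $X\setminus E$ is transverse to $Z$.

Conversely, suppose that some $X'\subsetneq S'$ is defined over $\oQ$. The components of the fibers of $p$ over $X'(\oQ)$ are weakly special and defined over $\oQ$. They meet $X$ in a Zariski-dense set. None of these intersections is transverse, because $dp(T_xX)$ has dimension at most $\dim X'<\dim S'$ at every smooth point $x$.
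\end{proof}

\section{Proof of Theorem~\ref{main-structure}}

\begin{proof}[\unskip\nopunct]
Take $E$ and the $\bfN_i$ from Theorem~\ref{master}. Discard the indices for which (i)--(iii) hold at no point of $X\setminus E$, and put $\varphi_i=\varphi_{\bfN_i}$. By (iii), each $\varphi_i(X)$ is defined over $k$.

\medskip
(1) Let $x\in X\setminus E$, with index $i$. By (i) and Lemma~\ref{fixed}(2), $\varphi_i$ is constant on $W_x$. So $\varphi_i(x)\in\varphi_i(S(k))$. By (ii) and \eqref{absolute}, the space $\theta(T_xX)+\og_x$ contains $\on_i$. Hence \eqref{criterion} holds if and only if it holds modulo $\on_i$, and the latter is the criterion \eqref{criterion} for $\varphi_i$.

\medskip
(2) Let $Z\not\subset E$ be an atypical special subvariety of $X$, and let $x\in Z\setminus E$ be very general, with index $i$. Then $\cD_Z=\cD_x$, and $Z=X\cap\tilde\varphi^{-1}(\cD_x)$ near $x$. As $k$ is countable, we also have $Z\subset W_x$. So $\varphi_i$ contracts $Z$.

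We work with germs at $\tilde\varphi(x)$. Let $\Xi=\tilde\varphi(X)$, which is a submanifold of $\cD$ since the rank is constant. Let $\Phi$ be the fiber of $\cD\to\cD_i$, and let $\cD_{i,x}$ be the image of $\cD_x$ in $\cD_i$. By (iii), $\Xi\cap\Phi$ is a submanifold of codimension $\dim\varphi_i(X)$ in $\Xi$, with tangent space $\theta(T_xX)\cap\on_i$. As $\cD_x\to\cD_{i,x}$ is a submersion, $\cD_x\cap\Phi$ is a submanifold of codimension $\codim_\cD\cD_x-\codim_{\cD_i}\cD_{i,x}$ in $\Phi$. Its tangent space $\og_x\cap\on_i$ contains $\oh{}^k_x$, by (i) and \eqref{absolute}. Now (i) and (ii) give
\[\on_i=\big(\theta(T_xX)\cap\on_i\big)+\oh{}^k_x.\]
So $\Xi\cap\Phi$ and $\cD_x\cap\Phi$ are transverse in $\Phi$. Their intersection is $\tilde\varphi(Z)$, because $\varphi_i$ contracts $Z$. Therefore
\[\codim_{\varphi(X)}\varphi(Z)=\dim\varphi_i(X)+\codim_\cD\cD_x-\codim_{\cD_i}\cD_{i,x}.\]
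Since $Z$ is atypical, $\codim_{\cD_i}\cD_{i,x}>\dim\varphi_i(X)$.
\end{proof}

\end{document}
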